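\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E\,}}
\def\TT{{\mathcal T}}
\def\PPP{{\mathscr P}}
\def\ee{\varepsilon}
\def\wt{\widetilde}

\begin{document}

\title{Girth, flat tori and the sharp order of Euclidean distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $c_p(G)$ denote the least distortion with which a finite graph $G$ embeds into $L_p$. We prove that the minimum of $c_2(G)$ over graphs of girth $g$ with all degrees at least $3$ is of order $\sqrt g$. This solves a problem posed by N. Linial in 2002, for which the known bounds were $\Omega(\sqrt g)$ and $O(g)$. An extremal graph is obtained from a covering induced by the doubling of a flat torus by adding one vertex. All its other vertices have the same prescribed degree.

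More generally, for graphs of girth at least $g$ and average degree at least $2+\ee$, where $1/g\le\ee\le1$, we determine the minimum of $c_p(G)$ up to absolute constants. It is of order $(\ee g)^{1-1/p}$ for $1\le p\le 2$ and of order $\max\{1,\sqrt{\ee g/p}\}$ for $p>2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite connected graph with its shortest path metric. For a metric space $X$ we write $c_X(G)$ for the least bi-Lipschitz distortion of an embedding of $G$ into $X$, see Definition \ref{DefDist}. We abbreviate $c_{L_p}(G)$ to $c_p(G)$. The \textit{girth} of $G$ is the length of its shortest cycle.

Linial, London and Rabinovich \cite{LLR} conjectured that $c_2(G)=\Omega(g)$ for every graph of girth $g$ in which all degrees are at least $3$ (we follow the formulation in \cite[Section 3.3]{Lin}). Linial, Magen and Naor \cite{LMN} proved that $c_2(G)=\Omega(\sqrt g)$, using Ball's notion of Markov type \cite{Ball}. In the other direction, Bourgain's theorem \cite{Bou} applied to graphs of logarithmic girth gives examples with $c_2(G)=O(g)$. The gap between these bounds is the first open problem in Linial's address to the 2002 International Congress of Mathematicians.

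\begin{question}[N. Linial, {\cite[Open Problem 1]{Lin}}]\label{Quest}
What is the smallest possible order of $c_2(G)$ for a graph $G$ of girth $g$ in which all degrees are at least $3$?
\end{question}

The closest earlier results concern weaker kinds of embeddings. Arzhantseva, Guentner and \v Spakula \cite{AGS} constructed regular graphs of growing girth which embed coarsely into Hilbert space. Ostrovskii \cite{Ost} constructed regular graphs of growing girth with bounded $c_1(G)$. Both constructions use homology coverings. The diameter of such a covering is exponential in its girth, and these results give no upper bound in Question \ref{Quest} better than $O(g)$.

We show that the answer to Question \ref{Quest} is $\sqrt g$. For $t>0$ put
$$
\Phi_p(t)=
\begin{cases}
\max\{1,\ t^{1-1/p}\}, & 1\le p\le 2,\\
\max\{1,\ \sqrt{t/p}\,\}, & 2<p<\infty.
\end{cases}
$$

\begin{theorem}\label{ThmUpper}
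For all integers $k\ge3$ and $g\ge 3$ there exists a finite connected graph $G$ of girth exactly $g$ and diameter less than $2g$ such that
\begin{enumerate}
\item one vertex of $G$ has degree greater than $k$, and all others have degree $k$,
\item $c_2(G)\le 144\sqrt g$,\label{ItemHilb}
\item $c_p(G)\le 2300\,\Phi_p(g)$ for every $p\in[1,\infty)$.\label{ItemLp}
\end{enumerate}
\end{theorem}

The lower bound of \cite{LMN} needs only an assumption on the average degree. If the average degree is $2+\ee$, where $0<\ee\le1$, it gives $c_2(G)=\Omega(\ee\sqrt g)$, see also \cite{BLMN}. Our second theorem replaces the factor $\ee$ by $\sqrt\ee$. Here $M_p(X)$ is the Markov type $p$ constant of $X$, see Definition \ref{DefMT}.

\begin{theorem}\label{ThmLower}
Let $0<\ee\le 1$ and $p\ge1$. Let $G$ be a finite connected graph of girth at least $g$ and average degree at least $2+\ee$. Then for every metric space $X$ with $M_p(X)<\infty$,
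$$c_X(G)\ge\frac{(\ee g)^{1-1/p}}{200\,M_p(X)}.$$
\end{theorem}

The two theorems match for all values of the parameters. We write $a\asymp b$ if $a/b$ lies between two positive absolute constants. All infima below are taken over finite connected graphs.

\begin{corollary}\label{CorLp}
Let $k,g\ge3$ be integers, $0<\ee\le1$ and $1\le p<\infty$.
\begin{enumerate}
\item Over graphs of girth $g$ with all degrees at least $k$ we have\label{CorMin}
$$\inf c_p(G)\asymp\Phi_p(g).$$
In particular $\inf c_2(G)\asymp\sqrt g$.
\item Over graphs of girth at least $g$ and average degree at least $2+\ee$ we have\label{CorAv}
$$\inf c_p(G)\asymp\Phi_p(\ee g).$$
\end{enumerate}
\end{corollary}

Corollary \ref{CorLp}(\ref{CorMin}) answers Question \ref{Quest}, and it shows that the conjecture stated above is false. We stress that the graphs of Theorem \ref{ThmUpper} are not regular, and the degree of the exceptional vertex is very large. We prove no upper bound for regular graphs, see Question \ref{QuestReg}.

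The same order appears for other targets of Markov type $2$. We denote by $\PPP_2(\R^d)$ the quadratic Wasserstein space over $\R^d$.

\begin{corollary}\label{CorTargets}
Let $g\ge3$ and $0<\ee\le 1$. Over graphs of girth at least $g$ and average degree at least $2+\ee$ we have $\inf c_X(G)\asymp\Phi_2(\ee g)$ in each of the following cases:
\begin{enumerate}
\item $X=\PPP_2(\R^d)$, where $d\ge1$,
\item the infimum is also taken over all compact flat manifolds $X$,
\item $X$ is an infinite-dimensional Banach space with $M_2(X)<\infty$ (here the constants depend on $M_2(X)$).
\end{enumerate}
\end{corollary}

Our construction resembles Zolotov's proof \cite{Zol} that flat tori have Markov type $2$ with constant $1$. He lifts a walk on a torus along a finite covering by a rescaled copy of the same torus, and then measures the displacement of the lift in Euclidean coordinates. Our examples can be described using such a covering. A graph of large girth is mapped to a flat torus, and the doubling of the torus is pulled back to the graph. The result is the homology covering of \cite{AGS,Ost}. Lifts of walks show that the coordinates of the doubled torus recover its metric up to the scale of the girth. The new step is to remove all larger scales by joining a sparse set of vertices to one new vertex. This creates no short cycles, and a large ball around the new vertex is a tree. So the new graph is covered by two pieces, each of which is drawn in a Hamming cube. We glue their embeddings with a partition of unity, a standard device in coarse geometry (see, e.g., \cite{DG}).

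\subsection*{Organization of the paper}
Section \ref{SecPrelim} fixes the notation and lists the results that we quote. The covering is described in Section \ref{SecCover}, and the graph of Theorem \ref{ThmUpper} is built in Section \ref{SecVertex}. In Section \ref{SecEmb} we embed this graph into $L_p$ and finish the proof of Theorem \ref{ThmUpper}. Section \ref{SecLift} contains the proof of Theorem \ref{ThmLower}. In Section \ref{SecCor} we derive the corollaries and state a remaining question.

\section{Definitions, preliminaries and notation}\label{SecPrelim}

Graphs have no loops or multiple edges. We write $V(G)$, $E(G)$ and $d_G$ for the vertex set, the edge set and the metric of $G$. The distance between two edges is the least distance between their endpoints. A walk $v_0,\dots,v_n$ is \textit{non-backtracking} if $v_{j-1}\ne v_{j+1}$ for $0<j<n$.

\begin{definition}\label{DefDist}
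A map $f:V(G)\to X$ has \textit{distortion at most} $D$ if for some $s>0$ and all $x,y\in V(G)$,
$$s\,d_G(x,y)\le d_X(f(x),f(y))\le Ds\,d_G(x,y).$$
The infimum of those $D$ for which such a map exists is $c_X(G)$.
\end{definition}

\begin{definition}[\cite{Ball}]\label{DefMT}
The constant $M_p(X)$ is the infimum of those $K\ge1$ for which
$$\E d_X(f(Z_T),f(Z_0))^p\le K^p\,T\,\E d_X(f(Z_1),f(Z_0))^p$$
holds for every stationary reversible Markov chain $\{Z_t\}$ on a finite set $S$, every map $f:S\to X$ and every integer $T\ge1$.
\end{definition}

\begin{proposition}\label{Known}
The following bounds hold.
\begin{enumerate}
\item $M_p(L_p)=1$ for $1\le p\le2$, see \cite{Ball}.
\item $M_2(L_p)\le4\sqrt{p-1}$ for $p\ge2$, see \cite[Theorem 1.2]{NPSS}.
\item $M_2(X)=1$ if $X$ is a compact flat manifold or $X=\PPP_2(\R^d)$, see \cite[Theorems 1 and 2]{Zol}; for the Wasserstein space see also \cite{ANN}.\label{KnownZol}
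\end{enumerate}
\end{proposition}

We also use the existence of finite connected $k$-regular graphs of arbitrarily large girth for every $k\ge3$, see \cite{ES}.

\begin{lemma}\label{Basic}
Let $G$ be a graph of girth at least $g$.
\begin{enumerate}
\item A non-backtracking walk of length at most $g/2$ is a shortest path.\label{BasicGeod}
\item A ball of integer radius $r$ with $2r+1<g$ induces a tree.\label{BasicBall}
\end{enumerate}
\end{lemma}
\begin{proof}
In a forest a non-backtracking walk is determined by its ends. So if the walk in (\ref{BasicGeod}) is not shortest, its union with a shortest path contains a cycle, and this cycle has length less than $g$. In (\ref{BasicBall}), an edge outside a breadth-first search tree of the ball would close a cycle of length at most $2r+1$.
\end{proof}

We denote by $h(z,z')$ the Hamming distance between $z,z'\in\{0,1\}^I$.

\begin{definition}\label{DefChart}
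Let $A\subset V(G)$ and let $I$ be a finite set. A map $z:A\to\{0,1\}^I$ is a \textit{chart} on $A$ if
\begin{enumerate}
\item $h(z(x),z(y))=1$ for all adjacent $x,y\in A$,
\item $h(z(x),z(y))\ge\frac12d_G(x,y)$ for all $x,y\in A$.
\end{enumerate}
\end{definition}

The next lemma is a special case of known moment estimates for Rademacher sums \cite{Hit}. We include a proof for completeness.

\begin{lemma}\label{Rad}
Let $\sigma_1,\dots,\sigma_m$ be independent uniform signs and let $q\ge1$. Then
$$\|\sigma_1+\dots+\sigma_m\|_q\ge\tfrac1{10}\min\{m,\sqrt{qm}\}.$$
\end{lemma}
\begin{proof}
The sum equals $m$ with probability $2^{-m}$. Hence for $m\le q$ its norm is at least $m/2$.

Let $m>q$ and $b=\lfloor q\rfloor\ge q/2$. Split the summands into $b$ blocks, each of size at least $m/(2b)$, and let $Y_1,\dots,Y_b$ be the block sums. If $Y$ is a sum of $n$ signs, then $\E Y^2=n$ and $\E Y^4\le3n^2$, so H\"older's inequality gives $\E|Y|\ge\sqrt{n/3}$. The whole sum has the same law as $\sum_j\sigma'_j|Y_j|$, where $\sigma'_j$ are new independent uniform signs. All of them are positive with probability $2^{-b}\ge2^{-q}$. Therefore the norm is at least
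$$\frac12\sum_{j=1}^b\E|Y_j|\ge\frac b2\sqrt{\frac m{6b}}\ge\frac{\sqrt{qm}}{10}.\qedhere$$
\end{proof}

\section{Coverings induced by the doubling of a torus}\label{SecCover}

Let $B$ be a finite connected $k$-regular graph with edge set $E$. Consider the flat torus $\TT=(\R/\Z)^E$. Map $B$ to $\TT$ by sending all vertices to the origin and winding each edge once around its own coordinate circle. Let $H$ be a connected component of the pull-back to $B$ of the covering
$$2\TT=(\R/2\Z)^E\longrightarrow\TT.$$

Only the following explicit description is used below. Identify $\{0,1\}^E$ with $(\Z/2\Z)^E$ and write $\mathbf 1_S$ for the indicator of $S\subset E$. Take the vertex set $V(B)\times\{0,1\}^E$, and join $(u,z)$ to $(v,z+\mathbf 1_{\{e\}})$ for every edge $e=uv$ of $B$. Then $H$ is a connected component of this graph. The projection $\chi(u,z)=u$ is a finite-sheeted covering $H\to B$. The lift of a walk changes the second coordinate by the indicator of the set of edges which the walk traverses an odd number of times.

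The following lemma is essentially contained in \cite{AGS,Ost}.

\begin{lemma}\label{Cover}
Suppose that $B$ has girth at least $N$. Then $H$ is a $k$-regular graph of girth at least $N$, and for any two vertices $x=(u,z)$ and $y=(v,z')$ of $H$,
$$h(z,z')\ge\min\{d_H(x,y),N\}.$$
\end{lemma}
\begin{proof}
A covering preserves degrees. A cycle of $H$ projects to a closed non-backtracking walk in $B$ of the same length, and such a walk contains a cycle. This gives the bound on the girth.

Let $S\subset E$ be the set on which $z$ and $z'$ differ, and assume that $|S|<N$. Then $S$ is a forest. Join $x$ to $y$ by a walk in $H$. Its projection goes from $u$ to $v$ and traverses exactly the edges of $S$ an odd number of times. So the vertices of odd degree in $S$ are $u$ and $v$ if $u\ne v$, and there are none if $u=v$. Every tree with an edge has at least two leaves, and a tree with exactly two leaves is a path. Thus $S$ is a path from $u$ to $v$, which is empty if $u=v$. The lift of this path starting at $x$ ends at $(v,z+\mathbf 1_S)=y$. Hence $d_H(x,y)\le|S|=h(z,z')$.
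\end{proof}

\section{Adding one vertex}\label{SecVertex}

\begin{proposition}\label{Graph}
For all integers $k,g\ge3$ there exist a finite connected graph $G$ and a vertex $o\in V(G)$ with the following properties.
\begin{enumerate}
\item The degree of $o$ is at least $2k$, and all other degrees are equal to $k$.\label{GDeg}
\item The girth of $G$ is exactly $g$.\label{GGirth}
\item $d_G(x,o)\le g-1$ for every vertex $x$.\label{GRad}
\item Each of the sets\label{GCharts}
$$A_0=V(G)\setminus\{o\},\qquad A_1=\{x\in V(G):d_G(x,o)<g/4\}$$
carries a chart.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $B$ be a finite connected $k$-regular graph of girth at least $N=2kg$, and let $H$ be the covering from Section \ref{SecCover}. Call a set of edges of $H$ \textit{separated} if any two distinct edges in it are at distance at least $g-2$ in $H$. Since $g\ge3$, a separated set is a matching.

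Take a non-backtracking walk $v_0,\dots,v_{kg}$ in $H$. It is a shortest path by Lemma \ref{Basic}(\ref{BasicGeod}). Hence the $k$ edges
$$e_j=v_{j(g-1)}v_{j(g-1)+1},\qquad 0\le j<k,$$
form a separated set. Extend it to a maximal separated set $M$, and let $P$ be the set of endpoints of the edges of $M$. We obtain $G$ from $H$ by deleting the edges of $M$ and adding a new vertex $o$ adjacent to all vertices of $P$.

Each vertex of $P$ loses one edge and gains one edge, and $|P|=2|M|\ge2k$. This proves (\ref{GDeg}).

A cycle of $G$ which avoids $o$ is a cycle of $H$, so its length is at least $N$. A cycle through $o$ consists of two edges at $o$ and a path in $H-M$ between two distinct vertices of $P$. If these vertices belong to different edges of $M$, the path has length at least $g-2$. If they belong to the same edge of $M$, the path together with this edge is a cycle of $H$, so the path has length at least $N-1$. Thus the girth is at least $g$. The edges of the path $v_1,\dots,v_{g-1}$ differ from $e_0$ and are within distance $g-3$ of it, so they are not in $M$. Therefore $o,v_1,\dots,v_{g-1},o$ is a cycle of length $g$ in $G$. This proves (\ref{GGirth}).

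By maximality every edge of $H$ is within distance $g-3$ of an edge of $M$. So every vertex of $H$ is within distance $g-2$ of $P$ in $H$. A shortest path from a vertex to the set $P$ contains no edge of $M$, and hence it survives in $G$. This proves (\ref{GRad}) and shows that $G$ is connected.

It remains to construct the charts. On $A_0=V(H)$ we take the second coordinate $(u,z)\mapsto z$. Vertices of $A_0$ which are adjacent in $G$ are adjacent in $H$, so their images are at Hamming distance $1$. Each deleted edge is replaced in $G$ by a path of length $2$ through $o$. Hence $d_G\le2d_H$ on $A_0$. Also $d_G<2g\le N$ by (\ref{GRad}). For $x=(u,z)$ and $y=(v,z')$ Lemma \ref{Cover} now gives
$$h(z,z')\ge\min\{d_H(x,y),N\}\ge\tfrac12d_G(x,y).$$

The set $A_1$ is a ball of integer radius $r<g/4$, and $2r+1<g$. By Lemma \ref{Basic}(\ref{BasicBall}) it induces a tree. Send $x\in A_1$ to the indicator of the set of edges on the path from $o$ to $x$ in this tree. The Hamming distance between the images of two vertices equals their distance in the tree, which is at least their distance in $G$. So this map is a chart.
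\end{proof}

\section{Embeddings and proof of Theorem \ref{ThmUpper}}\label{SecEmb}

In this section $G$, $o$, $A_0$ and $A_1$ are as in Proposition \ref{Graph}. Fix $p\in[1,\infty)$. Let $\xi$ be a symmetric real random variable with finitely many values, and let $\xi_1,\xi_2,\dots$ be independent copies of it. Put
$$\psi(n)=\big\|1-e^{i(\xi_1+\dots+\xi_n)}\big\|_p,\qquad \psi_*(m)=\inf_{n\ge m}\psi(n).$$

\begin{lemma}\label{Glue}
There exists a map $F$ from $V(G)$ to a complex $L_p$ space such that for all distinct vertices $x,y$ and $d=d_G(x,y)$,
$$\frac14\psi_*(\lceil d/2\rceil)\le\|F(x)-F(y)\|\le2\Big(\frac4g+\psi(1)\Big)d.$$
\end{lemma}
\begin{proof}
For $j=0,1$ let $z^j:A_j\to\{0,1\}^{I_j}$ be a chart. Take independent copies $\xi_a$ of $\xi$ indexed by $a\in I_j$. For $x\in A_j$ define the random complex number
$$u_j(x)=\exp\Big(i\sum_{a\in I_j}\xi_a z^j_a(x)\Big).$$
It has modulus $1$. Since $\xi$ is symmetric, we have
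\begin{equation}\label{EqPsi}
\|u_j(x)-u_j(y)\|_p=\psi\big(h(z^j(x),z^j(y))\big),\qquad x,y\in A_j.
\end{equation}

Define
$$\lambda_0(x)=\min\{1,\ 4d_G(x,o)/g\},\qquad\lambda_1(x)=1-\lambda_0(x).$$
The function $\lambda_j$ takes values in $[0,1]$, vanishes outside $A_j$ and changes by at most $4/g$ along an edge. Put $F_j(x)=\lambda_j(x)u_j(x)$ for $x\in A_j$ and $F_j(x)=0$ for $x\notin A_j$. Let $F=(F_0,F_1)$, regarded as a map to the $\ell_p$-sum of two complex $L_p$ spaces.

It suffices to check the upper bound for adjacent $x,y$. If both lie in $A_j$, then by \eqref{EqPsi}
$$\|F_j(x)-F_j(y)\|_p\le|\lambda_j(x)-\lambda_j(y)|+\|u_j(x)-u_j(y)\|_p\le\frac4g+\psi(1).$$
Otherwise $\lambda_j$ vanishes at one of the two vertices, and the left side equals $|\lambda_j(x)-\lambda_j(y)|\le4/g$. Summing over $j$ gives the upper bound.

For the lower bound choose $j$ with $\lambda_j(x)\ge1/2$; then $x\in A_j$. If $y\notin A_j$, then $\|F_j(x)-F_j(y)\|_p\ge1/2$, which is enough because $\psi\le2$. Suppose that $y\in A_j$. For $\alpha,\beta\ge0$ and complex numbers $u,v$ of modulus $1$ we have
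$$\alpha|u-v|\le|\alpha u-\beta v|+|\beta-\alpha|\le2|\alpha u-\beta v|.$$
Hence $\|F_j(x)-F_j(y)\|_p\ge\frac14\|u_j(x)-u_j(y)\|_p$. By \eqref{EqPsi} and Definition \ref{DefChart} the right side is at least $\frac14\psi_*(\lceil d/2\rceil)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmUpper}]
The statements on the girth, the diameter and the degrees follow from Proposition \ref{Graph}. It remains to choose $\xi$ in Lemma \ref{Glue}. Let $x\ne y$, $d=d_G(x,y)$ and $m=\lceil d/2\rceil$. Then $d<2g$ and $m\le g$.

First let $1\le p\le2$. Let $\xi$ take each of the values $\pi$ and $-\pi$ with probability $1/(2g)$, and the value $0$ otherwise. Then $e^{i(\xi_1+\dots+\xi_n)}$ equals $-1$ with probability $\frac12(1-(1-2/g)^n)$ and equals $1$ otherwise. In particular $\psi(1)=2g^{-1/p}$. For $n\ge m$ this probability is at least
$$\frac{1-e^{-d/g}}2\ge\frac d{6g},$$
because $1-e^{-t}\ge t/3$ on $[0,2]$. Hence $\psi_*(m)\ge2(d/(6g))^{1/p}\ge d/(3g)$. Lemma \ref{Glue} gives
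$$\frac d{12g}\le\|F(x)-F(y)\|\le12g^{-1/p}d.$$
So $F$ has distortion at most $144g^{1-1/p}$. For $p=2$ this proves (\ref{ItemHilb}).

Now let $p>2$ and $q=\min\{p,g\}$. Let $\xi=\pm1/g$ with equal probabilities, so that $\psi(1)\le1/g$. For $n\ge m$ put $S=\xi_1+\dots+\xi_m$ and $S'=\xi_{m+1}+\dots+\xi_n$. We have
$$2|\sin S|=\big|e^{i(S'+S)}-e^{i(S'-S)}\big|\le\big|1-e^{i(S'+S)}\big|+\big|1-e^{i(S'-S)}\big|.$$
Both terms on the right have $L_p$ norm $\psi(n)$. Therefore $\psi_*(m)\ge\|\sin S\|_p$. Since $|S|\le1$, we have $|\sin S|\ge|S|/2$. Using Lemma \ref{Rad} and the inequalities $m\le g$, $q\le g$, we get
$$\psi_*(m)\ge\frac12\|S\|_q\ge\frac{\min\{m,\sqrt{qm}\}}{20g}\ge\frac m{20g}\sqrt{\frac qg}.$$
Lemma \ref{Glue} gives
$$\frac d{160g}\sqrt{\frac qg}\le\|F(x)-F(y)\|\le\frac{10}g\,d.$$
So $F$ has distortion at most $1600\sqrt{g/q}=1600\,\Phi_p(g)$.

In both cases, taking real and imaginary parts maps complex $L_p$ into real $L_p$ with distortion at most $\sqrt2$. This proves (\ref{ItemLp}).
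\end{proof}

\section{Lifts of Markov chains and proof of Theorem \ref{ThmLower}}\label{SecLift}

As in \cite{LMN}, we compare the Markov type inequality with the drift of a walk in the universal covering. The simple random walk is slow on long paths of vertices of degree $2$. So we first remove the longest of these paths, and then use a chain whose steps are long enough to cross the others.

\begin{lemma}\label{Prune}
Let $L\ge1$ be an integer, and let $G$ be a nonempty finite graph with $|E(G)|\ge(1+1/L)|V(G)|$. Then $G$ has a nonempty subgraph $G'$ with the following properties, where degrees are taken in $G'$.
\begin{enumerate}
\item All degrees are at least $2$.
\item Among any $L$ consecutive vertices of a non-backtracking walk in $G'$ there is a vertex of degree at least $3$.\label{PruneBranch}
\end{enumerate}
\end{lemma}
\begin{proof}
Among the nonempty subgraphs with $|E(G')|\ge(1+1/L)|V(G')|$ choose one with the fewest vertices. It has a vertex of degree at least $3$. Every nonempty proper subset $U\subset V(G')$ is incident to more than $(1+1/L)|U|$ edges, since otherwise $U$ could be deleted. Applied to single vertices, this gives the first claim.

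Suppose that $L$ consecutive vertices of a non-backtracking walk all have degree $2$. If they are distinct, they are incident to at most $L+1$ edges. If they are not distinct, they contain the vertex set $U$ of a cycle, and $U$ is incident to exactly $|U|$ edges. Both cases are impossible.
\end{proof}

\begin{lemma}\label{Drift}
Let $G$, $G'$ and $L$ be as in Lemma \ref{Prune}. Suppose that $G$ is connected and has girth at least $g$. Put $\ell=8L$. There exists a stationary reversible Markov chain $\{Z_t\}$ on $V(G')$ such that $d_G(Z_1,Z_0)\le\ell$ and
$$\E d_G(Z_T,Z_0)\ge T\ell/2\qquad\text{whenever }T\ell\le g/2.$$
\end{lemma}
\begin{proof}
Let $Z_0$ have the distribution $\deg(v)/(2|E(G')|)$. To make one step from $v_0$, choose a uniformly random neighbour $v_1$ of $v_0$ in $G'$. For $0<j<\ell$ choose $v_{j+1}$ uniformly among the neighbours of $v_j$ other than $v_{j-1}$. Then move to $v_\ell$. If $v_0$ has the distribution of $Z_0$, the probability of a given non-backtracking walk $v_0,\dots,v_\ell$ is
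$$\frac1{2|E(G')|}\prod_{j=1}^{\ell-1}\frac1{\deg(v_j)-1},$$
cf. \cite{AHL}. This expression does not change when the walk is reversed. So the chain is stationary and reversible.

Concatenate the walks which make up the steps, and lift the result to the universal covering tree of the component of $Z_0$ in $G'$. Let $\wt Z_t$ be the position of the lift after $t$ steps, and let $R_t$ be its distance from $\wt Z_0$ in the tree. Condition on the first $t$ steps. The lift of the next step runs towards $\wt Z_0$ along some number $J\ge0$ of edges, and then moves away from $\wt Z_0$. Thus
$$R_{t+1}=R_t+\ell-2J.$$
The event $J\ge j$ requires the walk to follow one prescribed path of length $j$. By Lemma \ref{Prune}(\ref{PruneBranch}) at least $\lfloor(j-1)/L\rfloor$ interior vertices of this path have degree at least $3$. At each of them the prescribed edge is chosen with probability at most $1/2$. Hence the conditional expectation of $J$ is at most
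$$\sum_{j\ge1}2^{-\lfloor(j-1)/L\rfloor}=2L=\ell/4.$$
It follows that $\E R_T\ge T\ell/2$.

The path from $\wt Z_0$ to $\wt Z_T$ in the tree projects to a non-backtracking walk in $G$ of length $R_T\le T\ell\le g/2$. By Lemma \ref{Basic}(\ref{BasicGeod}) we have $d_G(Z_T,Z_0)=R_T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmLower}]
Put $L=\lceil2/\ee\rceil$. Then $|E(G)|\ge(1+1/L)|V(G)|$ and $\ell=8L\le24/\ee$. Let $T=\lfloor g/(2\ell)\rfloor$. If $T=0$, then $\ee g<48$, and the claim follows from $c_X(G)\ge1$ and $M_p(X)\ge1$.

Otherwise $T\ge g/(4\ell)\ge\ee g/96$. Let $f$, $s$ and $D$ be as in Definition \ref{DefDist}. Lemma \ref{Drift}, Jensen's inequality and Definition \ref{DefMT} give
$$(sT\ell/2)^p\le\E d_X(f(Z_T),f(Z_0))^p\le M_p(X)^p\,T\,(Ds\ell)^p.$$
Therefore
$$D\ge\frac{T^{1-1/p}}{2M_p(X)}\ge\frac{(\ee g)^{1-1/p}}{192\,M_p(X)}.\qedhere$$
\end{proof}

\section{Proofs of Corollaries \ref{CorLp} and \ref{CorTargets} and a question}\label{SecCor}

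Let $G^{(n)}$ denote the graph obtained from $G$ by replacing each edge with a path of length $n$.

\begin{lemma}\label{Subdiv}
For every finite connected graph $G$, every $n\ge1$ and every $p\in[1,\infty)$ we have $c_p(G^{(n)})\le24\,c_p(G)$.
\end{lemma}
\begin{proof}
Let $\rho$ be the metric of $G^{(n)}$ divided by $n$. It coincides with $d_G$ on $V(G)$. Let $f:V(G)\to L_p$ satisfy
$$d_G(u,v)/D\le\|f(u)-f(v)\|\le d_G(u,v),$$
and let $\tau$ send the vertices of $G$ to the standard basis of $\ell_p(V(G))$. Extend $f$ and $\tau$ affinely to each subdivided edge. With respect to $\rho$ the map $f$ is $1$-Lipschitz and $\tau$ is $2$-Lipschitz. So $(f,\tau)$ is $3$-Lipschitz.

We claim that
\begin{equation}\label{EqTau}
\|\tau(x)-\tau(y)\|\ge\tfrac12\min\{\rho(x,y),1\}.
\end{equation}
Let $x$ lie on the edge $uv$ at distance $t\le1/2$ from $u$. If $y$ lies on the same edge, the $u$-coordinates of $\tau(x)$ and $\tau(y)$ differ by at least $\rho(x,y)$. If $y$ lies on another edge $uv'$ at distance $t'$ from $u$, then the $v$-coordinates differ by $t$, the $v'$-coordinates differ by $t'$, and $t+t'\ge\rho(x,y)$. In the remaining case the $u$-coordinate of $\tau(y)$ is $0$, while that of $\tau(x)$ is at least $1/2$. This proves \eqref{EqTau}.

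If $\rho(x,y)\le4D$, then \eqref{EqTau} gives the lower bound $\rho(x,y)/(8D)$. If $\rho(x,y)>4D$, then passing to the nearest vertices of $G$ we get
$$\|f(x)-f(y)\|\ge\frac{\rho(x,y)-1}D-1\ge\frac{\rho(x,y)}{2D}.$$
Thus $(f,\tau)$ has distortion at most $24D$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorLp}]
For $p\le2$ apply Theorem \ref{ThmLower} with exponent $p$, and for $p>2$ apply it with exponent $2$. Together with Proposition \ref{Known} and the trivial bound $c_p(G)\ge1$ this gives the lower bound in (\ref{CorAv}). The lower bound in (\ref{CorMin}) is the case $\ee=1$. The upper bound in (\ref{CorMin}) is Theorem \ref{ThmUpper}.

For the upper bound in (\ref{CorAv}) put $n=\lfloor(2/\ee+1)/3\rfloor$. Then $n\ge1$, $n\ge1/(3\ee)$ and $3n-1\le2/\ee$. Let $G$ be the graph of Theorem \ref{ThmUpper} with $k=3$ and girth
$$g_0=\max\{3,\lceil g/n\rceil\}\le3\ee g+3.$$
The girth of $G^{(n)}$ is $ng_0\ge g$. Since $|V(G)|\le\frac23|E(G)|$, the graph $G^{(n)}$ has $n|E(G)|$ edges and at most $(n-\frac13)|E(G)|$ vertices. So its average degree is at least $2+2/(3n-1)\ge2+\ee$. Finally, by Lemma \ref{Subdiv},
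$$c_p(G^{(n)})\le24\cdot2300\,\Phi_p(3\ee g+3),$$
and $\Phi_p(3t+3)\le\sqrt6\,\Phi_p(t)$ for all $t>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorTargets}]
The lower bounds follow from Theorem \ref{ThmLower} and Proposition \ref{Known}(\ref{KnownZol}). By Corollary \ref{CorLp}(\ref{CorAv}), for the upper bounds it suffices to embed an arbitrary finite set $Y\subset\R^n$ with distortion at most $2$.

Let $R$ be large. Then $Y$ embeds isometrically into the flat torus $\R^n/R\Z^n$. The map
$$y\mapsto\frac1n\sum_{j=1}^n\delta_{y_j+jR}$$
from $Y$ to $\PPP_2(\R)\subset\PPP_2(\R^d)$ multiplies all distances by $n^{-1/2}$, because the monotone coupling is optimal on the line. Finally, by Dvoretzky's theorem \cite{Dvo} every infinite-dimensional Banach space contains a copy of the Euclidean space $\R^n$ with distortion at most $2$.
\end{proof}

The conjecture of \cite{LLR} is also stated in the literature for regular graphs, see \cite{LMN}. By Theorem \ref{ThmUpper}, any improvement of the bound $\Omega(\sqrt g)$ for regular graphs would have to fail as soon as a single vertex of larger degree is allowed. Our construction needs this vertex to reduce the diameter, and we do not know the answer to the following question.

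\begin{question}\label{QuestReg}
Do there exist $3$-regular graphs $G$ of arbitrarily large girth $g$ with $c_2(G)=O(\sqrt g)$?
\end{question}

\end{document}
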